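\documentclass[11pt, leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Rank two bundles on a quantum elliptic curve]{The moduli space of rank two bundles on a quantum elliptic curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A vector bundle on the analytic quantum elliptic curve $\bbC^*/q^{\bbZ}$, $|q|=1$, is an analytic quasiperiodic cocycle. For almost every $q$ we determine the separated moduli space of bundles of rank two with trivial determinant. It is the space of nonnegative convex piecewise affine functions with integer slopes: the complexified Lyapunov exponent is a complete continuous invariant. We also classify generic bundles up to isomorphism and obtain a form of noncommutative GAGA.
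\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
For $|q|\neq 1$, a vector bundle on the elliptic curve $\bbC^*/q^{\bbZ}$ is the same as a system
$$f(qz)=A(z)f(z)$$
with $A$ an invertible holomorphic matrix on $\bbC^*$. Such bundles were classified by Atiyah \cite{At}. The semistable ones of rank two with trivial determinant have moduli space $\mathbb P^1$.

Soibelman and Vologodsky \cite{SV} took these systems as the definition of sheaves on a \emph{quantum} elliptic curve when $|q|=1$ and $q$ is not a root of unity. Larsen and Lunts \cite{LL} studied the systems with Laurent polynomial coefficients, which are modules over $A_q=\bbC\langle z^{\pm1},\sigma^{\pm1}\rangle/(\sigma z-qz\sigma)$. They conjectured a noncommutative GAGA: under a Diophantine condition, the algebraic and analytic categories should be equivalent. Behind this conjecture lies the problem of finding what replaces Atiyah's classification. We address it in rank two.

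Throughout the paper $q=e^{2\pi i\alpha}$ with $\alpha$ irrational, and
\begin{equation}\label{dioph}
\lim_{n\to\infty}\tfrac1n\log|q^n-1|=0.
\end{equation}
This holds for almost every $\alpha$, and it is stronger than the condition in \cite{LL}.

For an open interval $I\subset\bbR$, let $\cO(I)$ be the algebra of holomorphic functions on the annulus $\log|z|\in I$. Put $X(I)=\SL_2(\cO(I))$, with the topology of locally uniform convergence. We call the elements of $X(I)$ \emph{cocycles}. The cocycles $A$ and
$$A^B(z)=B(qz)^{-1}A(z)B(z),\qquad B\in X(I),$$
are \emph{conjugate}. For $I=\bbR$ the conjugacy classes are the isomorphism classes of rank two bundles with trivial determinant.

Conjugacy classes need not be closed. So, as in the classical case, the moduli space should identify the bundles which no continuous function can separate. By an \emph{invariant} we mean a continuous function $X(I)\to\bbR$ which is constant on conjugacy classes.

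Invariants come from dynamics. Put $A^{(n)}(z)=A(q^{n-1}z)\cdots A(z)$ and
$$L_A(t)=\lim_{n\to\infty}\frac1n\int_0^1\log\|A^{(n)}(e^{t+2\pi i\theta})\|\,d\theta,\qquad t\in I.$$
Avila \cite{Av1} proved that $L_A$ is a profile in the following sense.

\begin{defn}
A {\bf profile} on $I$ is a nonnegative convex piecewise affine function with integer slopes. Its {\bf corners} are the points where the slope changes. A profile is {\bf generic} if it is positive and its slope increases by exactly $1$ at each corner. We denote by $\cP(I)$ the space of profiles, with the topology of locally uniform convergence.
\end{defn}

\subsection{The present paper}
Our main result says that the separated moduli space is $\cP(I)$.

\begin{thm}\label{main}
The map $X(I)\to\cP(I)$, $A\mapsto L_A$, is surjective. The invariants are exactly the functions $A\mapsto\phi(L_A)$ with $\phi:\cP(I)\to\bbR$ continuous.
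\end{thm}

For example, at every energy in the spectrum the critical almost Mathieu cocycle has profile $|t|$ \cite{Av1}. Hence no invariant distinguishes it from $\diag(z,z^{-1})$.

The proof rests on an exact classification.

\begin{thm}\label{class}
(1) The cocycles with generic profile form a dense $G_\delta$ in $X(I)$.

(2) The conjugacy classes in $X(\bbR)$ whose profile is generic, with $m$ corners and smallest slope $\nu$, are parametrized by the tuples
$$(c,z_1,\dots,z_m,\tau_1,\dots,\tau_m)\in(\bbC^*)^{2m+1},\qquad |z_1|<\dots<|z_m|,$$
for which $\log|c|+\nu t+\sum_i\max(0,t-\log|z_i|)$ is positive on $\bbR$. Two tuples give the same class if and only if they are related by a common rescaling of the $\tau_i$ and by the group generated by the $m+1$ monomial maps \eqref{moves}. Each class contains a matrix of Laurent polynomials.
\end{thm}

Call $A\in X(\bbR)$ \emph{algebraic} if it is conjugate to a matrix of Laurent polynomials.

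\begin{cor}\label{gaga}
For $A\in X(\bbR)$ the following are equivalent.

(a) $L_A$ has finitely many corners.

(b) Some algebraic cocycle has the same invariants as $A$.

(c) For some Laurent polynomial $v$, the module $A_q/A_q(\sigma+\sigma^{-1}-v)$ has the same invariants as $A$.

If $L_A$ is generic, these conditions hold if and only if $A$ itself is algebraic.
\end{cor}

Profiles with infinitely many corners occur, so the conjecture of \cite{LL} is not true as stated. The corollary shows that in rank two this is the only obstruction visible in the moduli space.

The closest earlier results concern cocycles whose profile has no corner. If the profile is positive, the cocycle can be diagonalized. If it is zero, Avila's almost reducibility theorem \cite{Av2,Av3} shows that conjugates of the cocycle accumulate at a constant; see Wang and Zhou \cite{WZ} for matrices of any size. Theorem \ref{main} treats all profiles, including those of critical and nonuniformly hyperbolic cocycles. Its conclusion is inseparability rather than convergence of conjugates.

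The local classification of $q$-difference systems at $z=0$ is in \cite{RSZ} for $|q|\ne1$, and in Di Vizio \cite{DV} for $|q|=1$ under Diophantine conditions. Ge and Jitomirskaya \cite{GJ} showed that, for most energies, a supercritical real Schr\"odinger cocycle of acceleration $k$ has exactly $2k$ orbits which carry a decaying solution. The marked orbits of Section \ref{sec models} play the same role here.

In Sections \ref{sec models} and \ref{sec rigid} we construct model cocycles from Borel series (compare \cite{MS}) and prove Theorem \ref{class}(2). The index argument there imitates Katz's treatment of rigid local systems \cite{Ka}, and the maps \eqref{moves} are Schlesinger transformations in the sense of \cite{JS}. In Section \ref{sec twist} we show that their dynamics forces an invariant to depend only on the profile.

Sections \ref{sec normal} and \ref{sec dense} prove Theorem \ref{class}(1). They use Aubry duality, as in \cite{GJYZ}, and a quantitative form of almost reducibility. We prove the latter in the form we need, but claim no novelty for almost reducibility itself. The use of a bounded dual eigenvector and of Lagrange interpolation comes from \cite{Ji,AJ} and appears also in \cite{GJ}. In Section \ref{sec real} we pass from generic to arbitrary profiles by means of Monge--Amp\`ere measures.

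\section{The profile of a cocycle}

We say that something holds \emph{over $J$} if it holds for $\log|z|\in J$, and \emph{on the circle $t$} if it holds for $\log|z|=t$. The word cocycle is also used for invertible holomorphic matrices of any size. We put $A^{(-n)}(z)=A^{(n)}(q^{-n}z)^{-1}$. A \emph{morphism} from $A$ to $A'$ is a holomorphic matrix $F$ with $F(qz)A(z)=A'(z)F(z)$.

We use Grauert's theorems \cite{Fo} in the following form. Holomorphic vector bundles and $\SL_2$-bundles on an annulus are trivial, and $X(\bbR)$ is dense in $X(I)$.

\subsection{Small divisors}
By \eqref{dioph}, the function
$$E(y)=\exp\sum_{n\ge1}\frac{y^n}{n(1-q^n)}$$
is holomorphic and nonzero for $|y|<1$. It satisfies $E(qy)=(1-y)E(y)$.

\begin{lemma}\label{small}
(1) Every unit of $\cO(I)$ has the form $cz^\nu b(qz)/b(z)$ with $b$ a unit. Locally, $c$ and $b$ can be chosen to depend continuously on the unit.

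(2) We have $\prod_{j=1}^n|1-q^jy|\le e^{o(n)}$ uniformly for $|y|=1$. For $y=1$, and locally uniformly for $|y|\ne1$, this product equals $\max(1,|y|)^ne^{o(n)}$.

(3) Let $S\subset[-2N,2N]$ be a union of a bounded number of intervals of integers. If $P$ is a polynomial with $\deg P<\#S$, then
$$\max_{|y|=1}|P(y)|\le e^{o(N)}\max_{j\in S}|P(q^j)|.$$
\end{lemma}

\begin{proof}
(1) Write the unit as $cz^\nu\exp\sum_{n\ne0}g_nz^n$ and take $\log b=\sum g_nz^n/(q^n-1)$.

(2) Unique ergodicity gives everything except the lower bound for $y=1$. That bound holds because the $n$-th Taylor coefficient of $E$ is $\prod_{j\le n}(1-q^j)^{-1}$, an observation of Hardy and Littlewood \cite{HL}.

(3) In the Lagrange interpolation formula, the numerators are at most $e^{o(N)}$ by (2). In absolute value, each denominator is a product of a bounded number of factors $\prod_{j\le n}|1-q^j|^{\pm1}$ with $n\le4N$.
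\end{proof}

\subsection{Known results}
The next theorem collects \cite[Theorems 5 and 6]{Av1} and \cite[Theorems 1.2--1.5]{AJS}; see also \cite{BJ}.

\begin{thm}\label{known}
(1) Consider matrix functions holomorphic near a circle, not necessarily invertible. The top Lyapunov exponent is jointly continuous in the matrix function and the rotation number, at every irrational rotation number.

(2) For $A\in X(I)$, the function $L_A$ is a profile.

(3) If $L_A(t)>0$, then $A$ is uniformly hyperbolic on the circle $t$ if and only if $t$ is not a corner. In that case the stable and unstable lines depend holomorphically on $z$ and on $A$.
\end{thm}

In particular $A\mapsto L_A$ is continuous. If $t$ is not a corner of a profile, then by convexity and integrality all nearby profiles are affine near $t$ with the same slope. So it is an open condition for a profile to be generic on a given compact interval.

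A \emph{face} of a profile is a maximal open interval on which it is positive and affine.

\begin{lemma}\label{face}
Over a face of $L_A$, the cocycle $A$ is conjugate to $\diag(cz^\nu,c^{-1}z^{-\nu})$, where $L_A(t)=\log|c|+\nu t$. The number $c$ is unique modulo $q^{\bbZ}$, and the endomorphisms of this diagonal cocycle are the constant diagonal matrices. If $A_j\to A$, then over any relatively compact subinterval the conjugacies and the numbers $c$ can be chosen to converge.
\end{lemma}

\begin{proof}
Trivialize the unstable and stable line bundles and apply Lemma \ref{small}(1). A morphism preserves these two bundles, and a solution of $b(qz)=\mu b(z)$ is a monomial.
\end{proof}

\begin{lemma}\label{local}
Let $\Phi$ be an invariant and let $A,A_j\in X(I)$. Suppose that over every $J\Subset I$ some conjugates of $A_j|_J$ converge to $A$. Then $\Phi(A_j)\to\Phi(A)$.
\end{lemma}

\begin{proof}
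A basic neighborhood of $A$ is defined by an inequality over a compact interval. Take $J$ containing this interval and approximate the conjugacies by elements of $X(\bbR)$.
\end{proof}

\section{The model cocycles}\label{sec models}

\subsection{Borel series}
Let
$$u(z)=cz^\nu\prod_{i=1}^m\Bigl(1-\frac z{z_i}\Bigr),\qquad
\Gamma_u(t)=\log|c|+\nu t+\sum_{i=1}^m\max(0,t-t_i),$$
where $t_i=\log|z_i|$. We call $u$ \emph{admissible} if $t_1<\dots<t_m$ and $\Gamma_u(t_i)>0$ for all $i$. Fix such a $u$.

The points $p=q^jz_i$ are called \emph{marked}, and we write $j=j(p)$. At $p$ we use the coordinate $x=z/p-1$. The map $z\mapsto qz$ preserves these coordinates.

Let $\cB(I)$ be the space of functions, defined over $I\setminus\{t_1,\dots,t_m\}$, of the form
\begin{equation}\label{borel}
h(z)+\sum_p\sum_{l=1}^k\frac{a_{p,l}}{(z-p)^l}.
\end{equation}
Here $h\in\cO(I)$, $k$ is finite, $p$ runs over the marked points over $I$, and $a_{p,l}$ decays exponentially in $|j(p)|$.

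\begin{lemma}
The space $\cB(I)$ is an algebra. Along the ray through a marked point $p$, each element has an asymptotic expansion in $\bbC((x))$. This expansion is the same from both sides, and its polar part is the term of \eqref{borel} at $p$.
\end{lemma}

\begin{proof}
By \eqref{dioph}, for each $\varepsilon>0$ distinct marked points satisfy
$$|p-p'|^{-1}\le C_\varepsilon e^{\varepsilon(|j(p)|+|j(p')|)}.$$
So if we multiply two series and expand in partial fractions, the coefficients still decay exponentially. A point on the ray close to $p$ has distance at least $|p-p'|/2$ from every other marked point $p'$. Hence the terms with $p'\ne p$ can be differentiated along the ray any number of times.
\end{proof}

Thus expansion at $p$ is a ring homomorphism, and an element whose expansions are all regular belongs to $\cO(I)$.

\subsection{The construction}
Put $D_u=\diag(u,u^{-1})$ and fix $\kappa\in(\bbC^*)^m$. Define numbers $k_p$ along the orbit of $z_i$ by
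$$k_{z_i}=\kappa_i,\qquad k_{qz_i}=\frac1{\kappa_i\,(z_iu'(z_i))^2},\qquad
k_{qp}=\begin{cases}u(p)^2k_p,&j(p)<0,\\ u(p)^{-2}k_p,&j(p)>0.\end{cases}$$
By Lemma \ref{small}(2), we have
\begin{equation}\label{decay}
|k_{q^jz_i}|=e^{-2\Gamma_u(t_i)|j|+o(|j|)},
\end{equation}
locally uniformly in $(u,\kappa)$. Let $e_p$ be the matrix unit $e_{12}$ if $j(p)\le0$ and $e_{21}$ if $j(p)>0$. Put $\Lambda_p=1+k_pe_p/x$. Then
\begin{equation}\label{lattice}
\Lambda_{qp}^{-1}D_u\Lambda_p\in\SL_2(\bbC[[x]])\quad\text{at every marked point }p.
\end{equation}
Indeed, the only entry which could have a pole is $(k_pu-k_{qp}u^{-1})/x$ if $j(p)<0$, and $(k_pu^{-1}-k_{qp}u)/x$ if $j(p)>0$. If $j(p)=0$, it is $u^{-1}-k_pk_{qp}u/x^2$. The definition of $k_p$ removes the pole in each case.

\begin{defn}
A matrix $G\in\SL_2(\cB(I))$ is {\bf adapted} to $(u,\kappa)$ if $\Lambda_p^{-1}G$ is regular at every marked point $p$ over $I$.
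\end{defn}

If $G$ is adapted, then $G(qz)^{-1}D_u(z)G(z)$ lies in $X(I)$ by \eqref{lattice}. Two adapted matrices differ by a right factor in $X(I)$. So the conjugacy class of this cocycle depends only on $(u,\kappa)$, and we denote it by $M(u,\kappa)$. Its profile is $|\Gamma_u|$, since away from the circles $t_i$ it is conjugate to $D_u$.

\begin{prop}\label{exist}
Adapted matrices exist over $\bbR$. Near any value of the parameters, $M(u,\kappa)$ is represented by a matrix of Laurent polynomials which depends continuously on $(u,\kappa)$.
\end{prop}

\begin{proof}
Fix a large $n$. We first treat the points with $|j(p)|>n$, and look for
$$G=1+\sum_{|j(p)|>n}\frac{r_p}{z-p}.$$
Since $e_p^2=0$, the matrix $\Lambda_p^{-1}G$ is regular at $p$ provided that
$$r_p=p\,k_pe_p\Bigl(1+\sum_{p'\ne p}\frac{r_{p'}}{p-p'}\Bigr).$$
Use the norm $\sup e^{\eta|j(p)|}\|r_p\|$, where $\eta=\min_i\Gamma_u(t_i)$. By \eqref{decay} and \eqref{dioph}, the right side is a contraction for large $n$, uniformly for nearby parameters. So there is a solution, and it depends continuously on the parameters. The function $\det G$ is regular at all marked points, is bounded near $0$, and tends to $1$ at $\infty$. Hence $\det G=1$.

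We treat the remaining points $p$ one at a time. At such a point the current matrix $G$ is regular. Choose $H\in\SL_2(\bbC[z])$ with $H\equiv G$ modulo $x^2$. One can take $H=G(p)\prod_{l=1}^3(1+\xi_lx\,n_l)$, where $n_1,n_2,n_3$ is a basis of $\mathfrak{sl}_2$ consisting of nilpotent matrices; this choice is continuous.

Now replace $G$ by $GH^{-1}\Lambda_p$, regarding $\Lambda_p$ as a rational function of $z$. The new matrix is adapted at $p$, because $\Lambda_p^{-1}(1+O(x^2))\Lambda_p$ is regular. The conditions at the other points are unaffected.

The resulting cocycle has polynomial growth at $0$ and $\infty$, so its entries are Laurent polynomials. It depends continuously on the parameters away from the circles $t_i$, and therefore everywhere by the maximum principle.
\end{proof}

\subsection{Isomorphisms between models}
Let $g$ be a nonzero constant, or $z$, or $1-z/z_i$. Put $u'(z)=u(z)g(qz)/g(z)$; in this paragraph primes do not denote derivatives. In the second case $c$ is replaced by $qc$. In the third case $z_i$ is replaced by $z_i'=q^{-1}z_i$.

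If $G$ is adapted to $(u,\kappa)$, then $G'=\diag(g,g^{-1})G$ is adapted to $(u',\kappa')$, where
$$\kappa'_l=g(z'_l)^2\,k_{z'_l}.$$
To see this, note that $G'(qz)^{-1}D_{u'}G'=G(qz)^{-1}D_uG$ is holomorphic. By \eqref{lattice}, it is then enough to check the condition at one point of each orbit, and at $z'_l$ it is clear. Thus $M(u',\kappa')=M(u,\kappa)$.

These transformations become monomial in the coordinates
$$\tau_l=\kappa_l\prod_{i>l}E(z_l/z_i)^{-2}\prod_{i<l}E(qz_i/z_l)^2.$$
A constant $g$ rescales all the $\tau_l$ by $g^2$. Using $E(qy)=(1-y)E(y)$ and $k_{z_i/q}=u(z_i/q)^{-2}\kappa_i$, we find that $g=z$ and $g=1-z/z_i$ give the maps
\begin{equation}\label{moves}
\begin{aligned}
S_0:\quad&c\mapsto qc,\qquad \tau_l\mapsto z_l^2\tau_l\quad\text{for all }l;\\
S_i:\quad&z_i\mapsto z_i/q,\qquad \tau_l\mapsto (z_l/z_i)^2\tau_l\quad\text{for }l>i,\\
&\tau_i\mapsto\Bigl(c\,(z_i/q)^\nu\prod_{l<i}\frac{z_i}{qz_l}\Bigr)^{-2}\tau_i.
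\end{aligned}
\end{equation}
Coordinates which are not listed are unchanged.

\section{A generic cocycle with finitely many corners is a model}\label{sec rigid}

The key point is that a single corner is rigid.

\begin{lemma}\label{rigid}
Let $A,A'\in X(J)$ have the same generic profile, with exactly one corner. If they are conjugate over each of the two faces, then they are conjugate over $J$.
\end{lemma}

\begin{proof}
It suffices to find a nonzero morphism $F$, in either direction, over an interval containing the corner. By Lemma \ref{face}, $F$ then extends over both faces. Its determinant is constant. If the determinant were zero, the image of $F$ would span an invariant line subbundle over $J$. The Lyapunov exponent of a line bundle is affine in $t$. Here it would equal $L_A$ or $-L_A$ on all of $J$, which is impossible. So a multiple of $F$ is a conjugacy.

Assume then that there is no nonzero morphism from $A'$ to $A$. Choose $t_-<t_+$ in the two faces. Over these faces choose $B_\pm$ and $B'_\pm$ which conjugate $A$ and $A'$ to $\diag(a_\pm,a_\pm^{-1})$, where $a_-=c_-z^\nu$ and $a_+=c_+z^{\nu+1}$.

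Let $W$ be the Banach algebra of Laurent series which converge absolutely over $[t_-,t_+]$. Let $W_+$ (resp.\ $W_-$) consist of the series in nonnegative (resp.\ nonpositive) powers of $z$ which converge absolutely on the circle $t_+$ (resp.\ $t_-$). Denote the truncations by $\pi_\pm$. Recall that on the Wiener algebra of a circle they commute with multiplication operators up to compact operators.

For $F\in M_2(W)$ put $F_\pm=(B'_\pm)^{-1}FB_\pm$ and
$$TF(z)=A'(z)^{-1}F(qz)A(z),\qquad \Theta F=(\pi_+F_+,\pi_-F_-).$$
The map $F\mapsto(\pi_+F,\pi_-F)$ is Fredholm, and so are Toeplitz operators with invertible symbol. Hence $\Theta$ is Fredholm. Write $\Theta=(\Theta^d,\Theta^o)$ for its diagonal and off-diagonal parts. Let $Rf(z)=f(qz)$. Then $T$ acts on the diagonal entries of $F_\pm$ by $R$, and on the off-diagonal entries by $a_\pm^{-2}R$ and $a_\pm^2R$.

We claim that $\Theta^d$ is surjective. Its image is closed, $R$-invariant and of finite codimension. If the image is proper, it is annihilated by an eigenfunctional of $R$. Since the numbers $q^n$ are distinct, this functional involves the coefficients of only one power $z^n$. Thus for all $F$
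$$\oint_{t_+}\tr(Y_+F)\,z^{-n}\frac{dz}z=\oint_{t_-}\tr(Y_-F)\,z^{-n}\frac{dz}z,\qquad Y_\pm=B_\pm d_\pm(B'_\pm)^{-1},$$
where $d_\pm$ are constant diagonal matrices, not both zero. So $Y_+$ and $Y_-$ have the same Laurent coefficients. They therefore define a nonzero morphism from $A'$ to $A$, contrary to our assumption. This proves the claim.

Let $V_0=\ker\Theta^d$, and let $V_1$ be the space of $F$ for which the four components of $\Theta^dF$ are constants. Then $\dim V_1/V_0=4$ and $(T-1)V_1\subset V_0$. The restriction of $\Theta^o$ to $V_0$ is Fredholm. Up to compact operators it intertwines $T-1$ with the direct sum of the four operators
$$\pi_\pm(a_\pm^{-2}R-1),\qquad \pi_\pm(a_\pm^2R-1)\qquad\text{on }W_\pm.$$
The monomial $a_\pm^{-2}$ has norm less than $1$ on the circle $t_\pm$. So the first two operators are invertible. The last two have the same indices as $\pi_\pm a_\pm^2$, namely $-2(\nu+1)$ on $W_+$ and $2\nu$ on $W_-$.

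Hence $T-1$ has index $-2$ on $V_0$, and index $2$ as a map $V_1\to V_0$. A nonzero element of its kernel is a morphism from $A$ to $A'$.
\end{proof}

\begin{prop}\label{is model}
Let $\Gamma$ be a generic profile on $\bbR$ with finitely many corners. Let $A\in X(I)$ have profile $\Gamma|_I$. Then $A$ is conjugate over $I$ to a model $M(u,\kappa)$ with $\Gamma_u=\Gamma$.
\end{prop}

\begin{proof}
The condition $\Gamma_u=\Gamma$ determines $\nu$, $|c|$ and the $|z_i|$. Over a face containing $t$, Lemma \ref{small}(1) reduces $u$ to the monomial $cz^\nu\prod_{t_i<t}(-z/z_i)$. By Lemma \ref{face}, we can therefore choose the arguments of $c$ and the $z_i$ so that $A$ is conjugate to $D_u$ over every face in $I$. If $I$ contains no corner, we are done.

For $t_i\in I$, let $J_i\subset I$ be the union of $t_i$ and the two adjacent faces. Apply Lemma \ref{rigid} to $A$ and $M(u,(1,\dots,1))$. We obtain $Y_i\in\SL_2(\cB(J_i))$, adapted to $(u,(1,\dots,1))$, with $A=Y_i(qz)^{-1}D_uY_i$.

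Over a common face, $Y_iY_{i+1}^{-1}$ is an automorphism of $D_u$, hence a constant diagonal matrix. Multiplying the $Y_i$ successively on the left by constants $\diag(g_i,g_i^{-1})$, we make them agree. Put $\kappa_i=g_i^2$ if $t_i\in I$, and $\kappa_i=1$ otherwise. If $G$ is adapted to $(u,\kappa)$, then the matrices $G^{-1}Y_i$ are holomorphic and glue to the required conjugacy.
\end{proof}

\subsection{Proof of Theorem \ref{class}(2)}
In view of Propositions \ref{exist} and \ref{is model}, it remains to decide when $M(u,\kappa)=M(u',\kappa')$, where $\Gamma_u$ and $\Gamma_{u'}$ are positive. By Lemma \ref{face}, the numbers $c,z_i$ agree with $c',z_i'$ modulo $q^{\bbZ}$. After applying the maps \eqref{moves}, we may assume that $u=u'$.

Then there are adapted matrices $G,G'$ which give the same cocycle. The matrix $G'G^{-1}\in\SL_2(\cB(\bbR))$ is an automorphism of $D_u$, so it is constant and diagonal over each face. Its expansions from the two sides of a circle agree, so all these constants are equal. Hence $\kappa'$ is a multiple of $\kappa$. \qed

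\section{Invariants of the models}\label{sec twist}

\begin{prop}\label{twist}
If $\Phi$ is an invariant on $X(\bbR)$, then $\Phi(M(u,\kappa))$ depends only on $\Gamma_u$.
\end{prop}

\begin{proof}
Fix $\nu$ and $m$, and put $y=(y_0,\dots,y_m)=(\log c,\log z_1,\dots,\log z_m)$. By Proposition \ref{exist}, the value of $\Phi$ is a continuous function $F(y,\tau)$. It is enough to show that $F$ is independent of $\tau$. For then \eqref{moves} shows that $F$ is unchanged when $c$ or some $z_i$ is multiplied by $q$, so it depends only on $\operatorname{Re}y$.

For $n\in\bbZ^{m+1}$ put $S^n=S_0^{n_0}\cdots S_m^{n_m}$. This map multiplies $c$ by $q^{n_0}$ and $z_i$ by $q^{-n_i}$. It multiplies $\tau_l$ by a power of $q$, which is independent of $y$, and by $\exp 2\Omega_l(y,n)$. Here $\Omega=(\Omega_1,\dots,\Omega_m)$ is the bilinear map
$$\Omega_l(y,n)=n_0y_l+\sum_{1\le i<l}n_i(y_l-y_i)-n_l\Bigl(y_0+\nu y_l+\sum_{1\le i<l}(y_l-y_i)\Bigr).$$

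Let $t=\operatorname{Re}y$. At $y=t$ the last bracket is $\Gamma_u(t_l)>0$. So there is a unique $n^*\in\bbR^{m+1}$ with $n_0^*=1$ and $\Omega(t,n^*)=0$. Its entries are rational functions of $t$, and $n_1^*,\dots,n_m^*$ tend to $0$ as $t_0\to\infty$.

Regard $\bbC^m$ as the subspace $y_0=0$. The linear map $\xi\mapsto\Omega(\xi,n^*)$ on $\bbC^m$ is triangular, with diagonal entries
$$1+\sum_{1\le i<l}n_i^*-(\nu+l-1)n_l^*.$$
These tend to $1$ as $t_0\to\infty$, so they are nonzero rational functions of $t$. By continuity of $F$, we may assume that none of them vanishes at our $t$.

By recurrence of linear flows on a torus, there are real $\lambda_j\to\infty$ such that $\lambda_jn^*$ and $\alpha\lambda_jn^*$ tend to $0$ modulo $\bbZ^{m+1}$. Let $n^j$ be the integer vector nearest to $\lambda_jn^*$. Then $q^{n^j_i}\to1$ for all $i$, and $\operatorname{Re}\Omega(y,n^j)\to0$. Thus at $y$ the map $S^{n^j}$ multiplies each $\tau_l$ by a number whose modulus tends to $1$.

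Let $\tau$ and $\tau'$ be arbitrary. To arrange that $S^{n^j}$ sends $\tau$ to $\tau'$ at the point $y+\xi^j$, we have to solve $\Omega(\xi^j,n^j)=b^j$, where the vectors $b^j$ can be chosen bounded. The maps $\lambda_j^{-1}\Omega(\cdot,n^j)$ converge to an invertible map, so there are solutions $\xi^j\to0$. Now use the invariance of $F$ under $S^{n^j}$ and let $j\to\infty$. We obtain $F(y,\tau)=F(y,\tau')$.
\end{proof}

\section{A normal form for cocycles of subexponential growth}\label{sec normal}

In this section all objects depend on an integer $N$, and limits and estimates are taken along a fixed nonprincipal ultrafilter. A sequence of matrix functions is \emph{moderate} if it is holomorphic and bounded by $e^{o(N)}$ on a fixed annulus around the unit circle. It is \emph{negligible} if it is bounded there by $e^{-cN}$ for a fixed $c>0$. We allow the annulus to shrink finitely many times.

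The moderate constants modulo the negligible ones form a field. By the three circles theorem, a moderate sequence which is exponentially small on the unit circle is negligible.

A sequence $C$ of $k\times k$ cocycles is \emph{neutral} if $\max_{|n|\le N}\|C^{(n)}\|\le e^{o(N)}$ on a fixed annulus. This property is preserved by negligible perturbations and by conjugation by $B$ with $B^{\pm1}$ moderate. It also passes to the diagonal blocks of a block triangular matrix.

\begin{prop}\label{normal}
If $C$ is neutral, then there is $B$ with $B^{\pm1}$ moderate such that $C^B-C_0$ is negligible. Here $C_0$ is a constant matrix in Jordan form, and the moduli of its eigenvalues tend to $1$.
\end{prop}

The main step is to find one eigenvector.

\begin{lemma}\label{eigen}
If $C$ is neutral, then there are numbers $\mu$ with $|\mu|\to1$ and a moderate vector function $f$ with the following properties. The difference $C(z)f(z)-\mu f(qz)$ is negligible, and $\|f\|\ge e^{-o(N)}$ on a fixed annulus.
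\end{lemma}

\begin{proof}
Define $T$ by $(Tf)(qz)=C(z)f(z)$, and let it act on sequences of Laurent coefficients. For some fixed $h>0$ and some $\varepsilon\to0$ with $\varepsilon\ge1/N$, its $k\times k$ matrix entries satisfy
\begin{equation}\label{entries}
\|T^n(a,b)\|\le e^{\varepsilon(N+|n|)-h|a-b|},\qquad T(a+j,b+j)=q^{-j}T(a,b).
\end{equation}
So the spectrum of $T$ on $\ell^\infty$ lies in the annulus $|\log|\mu||\le\varepsilon$.

A boundary point of the spectrum has approximate eigenvectors of norm $1$. We translate them so that the entry at $0$ has norm at least $1/2$, which multiplies the eigenvalue by a power of $q$. Passing to a pointwise limit, we obtain
$$Tu=\mu u,\qquad \|u\|_\infty\le1,\qquad\|u_0\|\ge1/2.$$
The translate $(u_{b+j})_b$ is an eigenvector with eigenvalue $q^j\mu$.

\smallskip
\noindent\emph{Step 1.} Fix $0<\lambda\le1$, and put $M=\lfloor\lambda N\rfloor$ and $d=k(4M+1)$. We construct a polynomial $P$ of degree $d$, whose coefficients have $\ell^1$-norm $1$, such that
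\begin{equation}\label{CH}
\|P(T)(a,b)\|\le e^{o(N)-hM/2-h|a-b|/2}\qquad\text{for }|a|\le M\text{ and all }b.
\end{equation}
Let $T'$ be the transpose of $T$. On $\ell^2$ consider the Hilbert norm
$$\|g\|_*^2=\sum_{n\ge0}e^{-4\varepsilon n}\|T'^ng\|^2.$$
It is within a factor $e^{o(N)}$ of the usual norm, and $\|T'\|_*\le e^{2\varepsilon}$. Let $\Pi$ be the orthogonal projection, for this norm, onto the $d$-dimensional space of sequences supported in $[-2M,2M]$.

Let $g$ be a unit vector supported in $[-M,M]$, and let $n\le d$. By \eqref{entries}, we have $\|(1-\Pi)T'^ng\|_*\le e^{o(N)-hM}$. The identity
$$T'^ng-(\Pi T')^ng=\sum_{i=1}^n(\Pi T')^{n-i}(1-\Pi)T'^ig$$
shows that its left side satisfies the same bound.

Take for $P$ the normalized characteristic polynomial of $\Pi T'$ on the range of $\Pi$. By the Cayley--Hamilton theorem, $\|P(T')g\|\le e^{o(N)-hM}$. Taking the geometric mean of this bound and the one given by \eqref{entries}, we get \eqref{CH}.

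\smallskip
\noindent\emph{Step 2.} Call $a\in\bbZ$ a \emph{peak} if $u_a\ne0$ and $\|u_b\|\le\|u_a\|e^{h|a-b|/4}$ for all $b$. Let $a$ be a peak and $|j-a|\le M$. Applying row $a-j$ of $P(T)$ to the translate $(u_{b+j})_b$, we find that
$$|P(q^j\mu)|\le e^{o(N)-hM/2}.$$
Suppose that $[-N,N]$ contains $2k+1$ peaks at mutual distances greater than $2M$. Then this bound holds for $(2k+1)(2M+1)>d$ values of $j$. By Lemma \ref{small}(3), $P(\mu y)$ is exponentially small for $|y|=1$. This contradicts the normalization of $P$, because $|\mu|^d=e^{o(N)}$.

Since $\lambda$ was arbitrary, the ratios $a/N$, for peaks $a\in[-N,N]$, have at most $2k$ possible limits. So there is a fixed $0<c<1/2$ such that all peaks in $[-2cN,2cN]$ are $o(N)$. For every $b$, the function $a\mapsto\|u_a\|e^{-h|a-b|/4}$ attains its maximum at a peak. Therefore
$$\|u_b\|\le e^{o(N)-h|b|/4}\qquad\text{for }|b|\le cN.$$

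\noindent\emph{Step 3.} The function $f=\sum_{|b|\le cN/2}u_bz^b$ is moderate. The coefficients of $(T-\mu)f$ of index $|a|>3cN/4$ are exponentially small in $|a|$, by \eqref{entries}. For the other coefficients write $(T-\mu)f=-(T-\mu)(u-f)$. The terms with $cN/2<|b|\le cN$ are exponentially small by Step 2, and those with $|b|>cN$ by \eqref{entries}. So $(T-\mu)f$ is negligible.

Finally, suppose that $f(z_*)$ is exponentially small at some point $z_*$ of an annulus on which these estimates hold. By neutrality, $f(q^nz_*)$ is exponentially small for $0\le n\le N$. Apply Lemma \ref{small}(3) to $y^{\lfloor cN/2\rfloor}f(z_*y)$. It shows that $f$ is exponentially small on the circle through $z_*$, which contradicts $\|u_0\|\ge1/2$.
\end{proof}

\subsection{Proof of Proposition \ref{normal}}
We first complete $f$ to a matrix $B$ with $B^{\pm1}$ moderate. For $k=1$ take $B=f$. Otherwise, let $K=e^{o(N)}\ge N$ bound $f$, its derivative and $1/\|f\|$. Put $\rho=K^{-4}$.

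Apply a random constant unitary matrix to $f$. At a given point, the probability that $|f_1|+|f_2|\le2\rho$ is $O((K\rho)^4)$. It suffices to test $O((K/\rho)^2)$ points to ensure that $|f_1|+|f_2|\ge\rho$ on the whole annulus. Since $K^6\rho^2\to0$, we may assume that this inequality holds.

Now use the usual corona construction. Put $s=|f_1|^2+|f_2|^2$, and solve
$$\bar\partial w=\overline{(f_1f_2'-f_2f_1')}\,/s^2$$
by the Cauchy transform. Then $g_1=\bar f_1/s+wf_2$ and $g_2=\bar f_2/s-wf_1$ are holomorphic and moderate, and $f_1g_1+f_2g_2=1$. Let $B$ have the columns $f$, $g_1e_2-g_2e_1$, $e_3,\dots,e_k$. Then $\det B=1$, and the first column of $C^B$ is $\mu e_1$ up to a negligible error.

By induction on $k$, we may now assume that $C$ is upper triangular with constant diagonal entries $\mu_i$, where $|\mu_i|\to1$.

Call $\mu_i$ and $\mu_j$ \emph{resonant} if $\mu_i-q^l\mu_j$ is negligible for some $l=o(N)$. This is an equivalence relation. Conjugating by a diagonal matrix of powers $z^{o(N)}$ and making a negligible change, we may assume that resonant entries are equal.

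By \eqref{dioph}, the bound $|\mu_i-q^l\mu_j|\ge e^{-o(N)}$ holds for all $|l|\le N$ with at most one exception. If the exceptional $l$ is $o(N)$, then $\mu_i=\mu_j$ and $l=0$. Hence for some fixed $c>0$ the bound holds whenever $0<|l|\le cN$.

Conjugation by $1+b(z)e_{ij}$, $i<j$, adds $\mu_ib(z)-\mu_jb(qz)$ to the entry $(i,j)$. Otherwise it changes only entries farther from the diagonal. So a moderate $b$ removes the terms of degree $0<|l|\le cN$ from this entry, and the terms of degree $|l|>cN$ are negligible. Proceeding away from the diagonal, we make $C$ constant. It remains to put this triangular matrix in Jordan form over the field of moderate constants modulo negligible ones. \qed

\section{Generic cocycles are dense}\label{sec dense}

\subsection{Winding numbers}
Let $\mathcal A$ be the $C^*$-algebra generated by unitaries $U,V$ with $VU=qUV$. Let $\Tr$ be its trace, extended to matrices by summing over the diagonal. For a matrix series $P=\sum P_{ab}z^a\sigma^b$, converging absolutely near $(t,s)\in\bbR^2$, put
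$$P(t,s)=\sum P_{ab}e^{at+bs}U^aV^b.$$
We call $P$ \emph{regular} at $(t,s)$ if $P(t,s)$ is invertible. In that case we put
$$w_1=\Tr(P^{-1}\partial_tP),\qquad w_2=\Tr(P^{-1}\partial_sP).$$
These numbers are additive for products. They are constant in continuous families of regular elements, and in particular locally constant in $(t,s)$. This is because $\partial_t$ and $\partial_s$ act as derivations of $\mathcal A$ which are annihilated by $\Tr$.

For a cocycle $C$ we have $\sigma-C^B=B(qz)^{-1}(\sigma-C)B(z)$. So the regular points of $\sigma-C$ and its winding numbers $w_1,w_2$ are invariant under conjugation. The next lemma is Mather's argument \cite{Ma}.

\begin{lemma}\label{mather}
Let $\sigma-C$ be regular at $(t,s)$. Then near the circle $t$ the cocycle $C$ has an idempotent endomorphism $\Pi$ of rank $w_2$. For some $\varepsilon>0$ it satisfies, on that circle and for $n\ge0$,
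$$\|C^{(n)}\Pi\|=O(e^{(s-\varepsilon)n}),\qquad \|C^{(-n)}(1-\Pi)\|=O(e^{-(s+\varepsilon)n}).$$
It does not change when $s$ moves through regular values.
\end{lemma}

\begin{proof}
Put $T=V^{-1}C(e^tU)$, so that $T^n=V^{-n}C^{(n)}(e^tU)$. The automorphisms $V\mapsto\mu V$, $|\mu|=1$, of $\mathcal A$ multiply $T$ by $\mu^{-1}$. So the spectrum of $T$ is rotation invariant, and it misses the circle of radius $e^s$.

Let $\Pi$ be the Riesz projection for the inside of this circle. It is the average of $e^s(e^s-T)^{-1}$ under the automorphisms. Hence it is a function of $U$, and its trace is $w_2$. It depends holomorphically on $t$, so it is a holomorphic function of $z$. The estimates follow from the spectral radius formula.
\end{proof}

\begin{prop}\label{split}
Let $s_-<s_0<s_+$. Suppose that $\sigma-C$ is regular at $(t,s)$ for all $t$ near $t_0$ and all $s\in[s_-,s_+]\setminus\{s_0\}$. Suppose that the values of $w_2$ at $s_-$ and $s_+$ differ by $k\ge2$.

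Then there are matrices $\delta$ of Laurent polynomials, arbitrarily close to $0$ in $\cO(\bbR)$, with the following property. For some $s\in(s_-,s_+)$, the element $\sigma-C-\delta$ is regular at $(t_0,s)$, and its $w_2$ lies strictly between these two values.
\end{prop}

\begin{proof}
Rescale so that $t_0=s_0=0$. By Lemma \ref{mather}, near the unit circle $C$ is conjugate to $C_1\oplus C_2$, where $C_1$ has size $k$ and $\sigma-C_2$ is regular at $(0,0)$. Moreover $\|C_1^{(n)}\|\le e^{o(|n|)}$ on each nearby circle, and hence on an annulus by the maximum principle. By Proposition \ref{normal}, there is $B$ with $B^{\pm1}$ moderate such that $C^B-C_0\oplus C_2$ is negligible.

Choose a Jordan block of $C_0$ of the largest size $j$, and let $\mu$ be its eigenvalue. If $j=1$, choose it with $|\mu|$ maximal. Let $Z$ be the matrix unit in the lower left corner of this block. For a small fixed $\varepsilon>0$ put
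$$\theta=e^{-\sqrt\varepsilon N},\qquad \eta=(\theta\mu/|\mu|)^j.$$
The eigenvalues of this block of $C_0+\eta Z$ have moduli $|\mu|+\theta\operatorname{Re}\zeta+O(\theta^2)$, where $\zeta^j=1$. The modulus of any other eigenvalue differs from $|\mu|$ either by a negligible amount or by at least $e^{-o(N)}$. We take $\varepsilon$ so small that these negligible amounts, and the negligible error in $C^B$, are $o(\theta^k)$.

Fix $0<b<1$ with $b>\operatorname{Re}\zeta$ for all the roots $\zeta\ne1$. The circle of radius $e^s=|\mu|+b\theta$ has eigenvalues of $C_0+\eta Z$ on both sides. Its distance from each of them is at least a fixed multiple of $\theta$. All blocks have size at most $j$, so by Cramer's rule the resolvent on this circle is $O(\theta^{-j})=O(1/|\eta|)$.

Therefore $\sigma-(C_0+\eta Z)\oplus C_2$ is regular at $(0,s)$, with inverse of norm $O(1/|\eta|)$. Its $w_2$ is that of $\sigma-C_2$ plus the number of eigenvalues inside the circle, so it lies strictly between the two given values.

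Let $\delta$ be the truncation of $\eta B(qz)(Z\oplus0)B(z)^{-1}$ to the degrees $|l|\le\varepsilon N$. Since $B^{\pm1}$ are moderate, on the unit circle we have
$$(C+\delta)^B=(C_0+\eta Z)\oplus C_2+o(|\eta|).$$
So $\sigma-C-\delta$ is regular at $(0,s)$, with the same $w_2$. Finally, over $[-H,H]$ we have $\|\delta\|\le\theta e^{H\varepsilon N+o(N)}$. This tends to $0$ if $\varepsilon<H^{-2}$.
\end{proof}

\subsection{Proof of Theorem \ref{class}(1)}
Fix a compact interval $K\subset I$. By Baire's theorem, it suffices to prove that the open set of cocycles whose profile is generic on $K$ is dense.

Let $K'\subset I$ be any compact interval containing $K$ in its interior. Let $W$ be the algebra of Laurent series which converge absolutely over $K'$, and put
$$Y=\{A\in M_2(W):\ |\det A-1|<1\}.$$
For $A\in Y$, let $L_A$ be the profile of $(\det A)^{-1/2}A$. The Lyapunov exponents of $A$ are $e_A\pm L_A(t)$, where $e_A$ is independent of $t$. By Grauert's approximation theorem, it is enough to prove the density statement in $Y$.

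We shall use the following consequence of Lemmas \ref{face} and \ref{mather} and Theorem \ref{known}(3). If $|s-e_A|<L_A(t)$, then
\begin{equation}\label{slope}
\sigma-A\text{ is regular at }(t,s)\iff t\text{ is not a corner},
\end{equation}
and in that case $w_1=L_A'(t)$. For the last equality, diagonalize $A$. One diagonal entry of $\sigma-A$ is then homotopic to $z^{L'_A(t)}$ and the other to $\sigma$.

\subsubsection{Making the profile positive}
Suppose first that $L_A$ vanishes near $t_0$. By unique ergodicity, the normalized cocycle grows subexponentially on the nearby circles. So Proposition \ref{split} applies with $s_0=e_A$ and $k=2$. By Lemma \ref{mather}, it gives arbitrarily small perturbations with $L(t_0)>0$. Thus the closed set of $A$ whose profile vanishes on a given interval is nowhere dense.

Now assume, for a contradiction, that $L_A$ has a zero in $K$ for all $A$ in a nonempty open set $O\subset Y$. By Baire's theorem, for $A$ in a dense subset $O'\subset O$ the zero is a single point, with adjacent slopes $-a<0<b$. Choose $A\in O'$ with $a+b$ minimal, and choose $t_-<t_+$ in the two adjacent faces.

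If $A'\in O'$ is close to $A$, then by minimality its zero is its only corner in $[t_-,t_+]$. Therefore
$$bL_{A'}(t_-)+aL_{A'}(t_+)=ab(t_+-t_-).$$
By continuity this holds for all $A'$ near $A$.

Let $\Pi_\pm$ be the projection onto the unstable line of $A'$ along the stable line, near the circle $t_\pm$. For a traceless Laurent polynomial $F$, the derivative of $L(t_\pm)$ along $A'\exp(\varepsilon F)$ is the real part of the mean of $\tr(\Pi_\pm F)$ over that circle. It follows that $b(2\Pi_--1)$ and $-a(2\Pi_+-1)$ have the same Laurent coefficients. Comparing eigenvalues gives $a=b$. So for every $A'$ near $A$, the projections $\Pi_-$ and $1-\Pi_+$ are restrictions of a single idempotent endomorphism over $[t_-,t_+]$.

In particular, over this interval $A$ is conjugate to a scalar multiple of $\diag(\ell,\ell^{-1})$, where $\ell=cz^{-a}$. We have $|\ell|>1$ on the circle $t_-$ and $|\ell|<1$ on the circle $t_+$. In this frame, perturb the cocycle by a factor $\exp(\varepsilon F)$. To first order, the invariant line near the first axis is spanned by $(1,\varepsilon y)$, where
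$$\ell^2y(qz)-y(z)=F_{21}(z).$$
This equation has a unique solution $y_\pm$ on each of the two circles, depending continuously on $F_{21}$.

We have shown that $y_-$ and $y_+$ have the same Laurent coefficients for a dense set of $F$. So the same is true for $F_{21}=1$. But in that case, with $Rf(z)=f(qz)$,
$$y_+=-\sum_{n\ge0}(\ell^2R)^n1,\qquad y_-=\sum_{n\ge1}(R^{-1}\ell^{-2})^n1.$$
The constant terms are $-1$ and $0$. This contradiction shows that the cocycles with $L_A>0$ on $K$ are dense in $Y$.

\subsubsection{Splitting the corners}
Let $O\subset Y$ be open and nonempty. Shrink $O$ and enlarge $K$ slightly. We may then assume that all $L_A$, $A\in O$, are positive on $K$ and have fixed slopes near its endpoints.

Choose $A\in O$ for which $L_A$ has the largest number of different slopes on $K$. This property is open. So we may assume that $A=\sum_{|j|\le d}a_jz^j$, with $d\ge1$ and $a_{\pm d}$ invertible. We claim that $L_A$ is generic on $K$.

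Suppose that the slope jumps by $k\ge2$ at $t_0$. Put $P=\sigma-A$ and $s_0=e_A$, and choose $t_-<t_+$ in $K$ in the adjacent faces. By \eqref{slope}, $P$ is regular at $(t,s)$ for $t\in[t_-,t_+]\setminus\{t_0\}$ and $s$ near $s_0$. Moreover $w_1$ jumps by $k$ at $t_0$. Write
$$\widetilde P=-a_d^{-1}Pz^d=z^{2d}+\sum_{j=0}^{2d-1}p_j(\sigma)z^j.$$
The matrix $p_0$ is constant and invertible. So the block companion matrix $C(\sigma)$ of $\widetilde P$ is a cocycle in the variable $\sigma$. The usual row and column operations give
$$\Xi_1\,(z-C(\sigma))\,\Xi_2=1\oplus\widetilde P,$$
where $\Xi_1$ and $\Xi_2$ are invertible matrices over $A_q$. Hence $z-C(\sigma)$ has the same regular points as $P$, and their winding numbers differ by constants.

Since $z\sigma=q^{-1}\sigma z$, Proposition \ref{split} applies with the roles of $z$ and $\sigma$ exchanged. It gives an arbitrarily small $\delta(\sigma)$ and a point $t_1\in(t_-,t_+)$ such that $z-C-\delta$ is regular at $(t_1,s_0)$, with an intermediate value of $w_1$.

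It remains to convert this into a perturbation of $A$. Choose $S>|s_0|$ with $e^S>\|A^{\pm1}\|$ in $M_2(W)$. Let $\mathcal R$ be the Banach algebra of series $\sum f_b\sigma^b$ with $f_b\in W$ and $\sum\|f_b\|e^{S|b|}<\infty$. The matrix $\Xi_1(z-C-\delta)\Xi_2$ is close to $1\oplus\widetilde P$ over $\mathcal R$. Taking a Schur complement, we obtain $P'\in M_2(\mathcal R)$ close to $P$. It is regular at $(t_1,s_0)$, and its $w_1$ lies strictly between the two slopes of $L_A$ at $t_0$.

By telescoping, $\sigma^b-A^{(b)}=H_b\,(\sigma-A)$ for every $b\in\bbZ$, with $\|H_b\|=O(e^{S|b|})$. Consequently the map
$$M_2(\mathcal R)\times M_2(W)\to M_2(\mathcal R),\qquad (H,A')\mapsto H\,(\sigma-A'),$$
has surjective differential at $(1,A)$. So it is open at that point, and $P'=H(\sigma-A')$ with $H$ close to $1$ and $A'$ close to $A$.

By \eqref{slope}, $L_{A'}$ has at $t_1$ a slope which $L_A$ does not have. It also has all the slopes of $L_A$ on $K$. This contradicts the choice of $A$, and Theorem \ref{class}(1) is proved. \qed

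\section{Every profile occurs}\label{sec real}

For a Laurent polynomial $v$ put
$$A[v]=\begin{pmatrix}v&-1\\1&0\end{pmatrix}$$
and write $L_v$ for its profile. With the action $\sigma f=A[v]^{-1}f(qz)$, the second basis vector generates the corresponding algebraic module. This identifies it with $A_q/A_q(\sigma+\sigma^{-1}-v)$.

For integers $a\le0\le b$, let $\cP_{a,b}$ be the set of profiles on $\bbR$ with smallest slope $a$ and largest slope $b$.

\begin{prop}\label{MA}
For every $\Gamma\in\cP_{a,b}$ there is $v=\sum_{\nu=a}^bv_\nu z^\nu$ with $L_v=\Gamma$ and with the following property. If $\Gamma_j\in\cP_{a,b}$ converge uniformly to $\Gamma$, then there are $v_j\to v$ with $L_{v_j}=\Gamma_j$.
\end{prop}

\begin{proof}
The polynomials $v$ form a space $\bbC^r$, where $r=b-a+1$. A continuous plurisubharmonic function $G$ on $\bbC^r$ has a Monge--Amp\`ere measure $(dd^cG)^r$, with the following properties \cite{BT,Kl}.

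(i) It depends weakly continuously on $G$, for locally uniform convergence. So each point in the support of a limit is a limit of points in the supports.

(ii) It is nonzero if $G-\log^+\|v\|$ is bounded.

(iii) It vanishes wherever $G$ is locally the maximum of at most $r$ pluriharmonic functions. Indeed, after subtracting one of them, $G$ is pulled back from $\bbC^{r-1}$.

Let $\zeta\to q$ run through a sequence of roots of unity, and let $Q$ be the order of $\zeta$. The trace of $A[v](\zeta^{Q-1}z)\cdots A[v](z)$ is invariant under $z\mapsto\zeta z$. So it has the form $\sum_{\nu=a}^bc_\nu(v)z^{\nu Q}$, where the $c_\nu$ are polynomials in $v$. Put
$$\ell_Q(v,t)=\max\Bigl(0,\ \max_\nu\bigl(\tfrac1Q\log|c_\nu(v)|+\nu t\bigr)\Bigr).$$
For a matrix in $\SL_2(\bbC)$, the logarithm of the spectral radius is $\log^+|\tr|+O(1)$. The Mahler measure of a polynomial of degree less than $r$ is comparable to its largest coefficient. Hence $\ell_Q$ differs by $O(1/Q)$ from the Lyapunov exponent of $A[v]$ over the rotation $\zeta$. By Theorem \ref{known}(1), $\ell_Q(v,t)\to L_v(t)$ locally uniformly.

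Let $K$ be a compact interval containing the corners of $\Gamma$. For $a\le\nu\le b$ put $\gamma_\nu=\min_{t\in K}(\Gamma(t)-\nu t)$. This is also the minimum over $\bbR$, and $\Gamma(t)=\max_\nu(\gamma_\nu+\nu t)$. Define
\begin{align*}
G_{Q,\Gamma}(v)&=\max\Bigl(0,\ \max_\nu\bigl(\tfrac1Q\log|c_\nu(v)|-\gamma_\nu\bigr)\Bigr)\\
&=\max\Bigl(0,\ \max_{t\in K}\bigl(\ell_Q(v,t)-\Gamma(t)\bigr)\Bigr).
\end{align*}
These plurisubharmonic functions converge locally uniformly to
$$G_\Gamma(v)=\max\Bigl(0,\ \max_{t\in K}\bigl(L_v(t)-\Gamma(t)\bigr)\Bigr).$$

As $\|v\|\to\infty$, the matrices $A[v]/\|v\|$ accumulate at matrices $\diag(v_\infty,0)$ with $v_\infty\ne0$. The top exponent of such a matrix is finite. So Theorem \ref{known}(1) gives $G_\Gamma=\log^+\|v\|+O(1)$. By (ii), the measure $\mu_\Gamma=(dd^cG_\Gamma)^r$ is nonzero.

By (iii), the measure $(dd^cG_{Q,\Gamma})^r$ is supported where $|c_\nu|=e^{Q\gamma_\nu}$ for all $\nu$. There $\ell_Q(v,\cdot)=\Gamma$. By (i), it follows that $L_v=\Gamma$ on the support of $\mu_\Gamma$.

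Take any $v$ in this support. Since $|G_{\Gamma_j}-G_\Gamma|\le\sup|\Gamma_j-\Gamma|$, property (i) gives points $v_j\to v$ in the supports of the $\mu_{\Gamma_j}$.
\end{proof}

\begin{prop}\label{lift}
For every $\Gamma\in\cP(I)$ there is $A_\Gamma\in X(I)$ with profile $\Gamma$ and with the following property. Let $\Gamma_j\to\Gamma$ in $\cP(I)$ and let $J\Subset I$. Then for large $j$ there are $A_j\in X(J)$ with profile $\Gamma_j|_J$, such that $A_j\to A_\Gamma$ over $J$.
\end{prop}

\begin{proof}
Suppose first that $\Gamma$ has finitely many corners. We may assume that $J$ contains them all. Let $\widetilde\Gamma$ be the maximum, on $\bbR$, of $0$ and the affine pieces of $\Gamma$. Define $\widetilde\Gamma_j$ in the same way from $\Gamma_j|_J$. For large $j$ these profiles lie in a single $\cP_{a,b}$, and $\widetilde\Gamma_j\to\widetilde\Gamma$ uniformly. So Proposition \ref{MA} applies.

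In general, cover $I$ by a locally finite chain of open intervals, each containing finitely many corners. We require that only consecutive intervals meet, and that $\Gamma$ be affine, positive and nonconstant near each overlap. This is possible, because the slopes tend to $\pm\infty$ at an end of $I$ where the corners accumulate.

Over each interval take the cocycle provided by the first case. Over an overlap, two consecutive cocycles have diagonal forms with first entries $cz^\nu$ and $c'z^\nu$, where $|c|=|c'|$ and $\nu\ne0$. By rotating the variable in one interval after another, we arrange that $c=c'$. The cocycles then glue to a cocycle on an $\SL_2$-bundle over $I$. Trivializing this bundle gives $A_\Gamma$.

Only finitely many intervals of the chain meet $\overline J$. Perform the same construction for $\Gamma_j$ over slightly smaller intervals, using the approximations from the first case. By Lemma \ref{face}, the rotations and the gluing maps can be chosen to converge. By Cartan's lemma on splitting matrices close to the identity \cite{Fo}, the trivializations over $J$ can be chosen to converge as well.
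\end{proof}

\section{The moduli space}

\subsection{Proof of Theorem \ref{main}}
Surjectivity is part of Proposition \ref{lift}. Functions of the form $\phi(L_A)$ with $\phi$ continuous are invariants by Theorem \ref{known}.

Conversely, let $\Phi$ be an invariant on $X(I)$. It restricts to an invariant on $X(\bbR)$. Let $\mathcal G$ be the set of generic profiles on $\bbR$ with finitely many corners. By Proposition \ref{twist}, $\Phi$ takes a single value $\psi(\Gamma)$ on the models with $\Gamma_u=\Gamma\in\mathcal G$. Proposition \ref{is model} and Lemma \ref{local} give the following statement.

\medskip
\noindent{\it Claim. Let $A\in X(I)$ and $\Gamma_j\in\mathcal G$. Suppose that over every $J\Subset I$ the cocycle $A$ is a limit of cocycles with profiles $\Gamma_j|_J$. Then $\psi(\Gamma_j)\to\Phi(A)$.}
\medskip

For $\Gamma\in\cP(I)$ put $\phi(\Gamma)=\Phi(A_\Gamma)$. By the claim and Proposition \ref{lift},
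\begin{equation}\label{limit}
\psi(\Gamma_j)\to\phi(\Gamma)\quad\text{whenever }\Gamma_j\in\mathcal G\text{ and }\Gamma_j|_I\to\Gamma.
\end{equation}

Now let $A\in X(I)$ be arbitrary. By Theorem \ref{class}(1), there are $A_j\to A$ with generic profiles. Let $K_j$ be an exhaustion of $I$ by compact intervals. The restriction of $L_{A_j}$ to $K_j$ extends to some $\Gamma_j\in\mathcal G$. Indeed, if it decreases toward an end of $K_j$, we add corners just beyond that end until the slope is $0$, and then we continue affinely.

The claim gives $\psi(\Gamma_j)\to\Phi(A)$, while \eqref{limit} gives $\psi(\Gamma_j)\to\phi(L_A)$. Hence $\Phi(A)=\phi(L_A)$.

This argument also shows that every point of the metrizable space $\cP(I)$ is a limit of restrictions of elements of $\mathcal G$. So \eqref{limit} and a diagonal argument imply that $\phi$ is continuous. \qed

\subsection{Proof of Corollary \ref{gaga}}
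The profile of a matrix of Laurent polynomials grows at most linearly, so it has finitely many corners. Since each $L_A(t)$ is an invariant, (b) implies (a). Proposition \ref{MA} and Theorem \ref{main} show that (a) implies (c), and clearly (c) implies (b). The last assertion follows from Theorem \ref{class}(2). \qed

\medskip
Our proofs use both the condition \eqref{dioph} and the restriction to $\SL_2$. We do not know the answers to the following questions.

\medskip
\noindent{\bf Question 1.} Does Theorem \ref{main} hold for every irrational $\alpha$?

\medskip
\noindent{\bf Question 2.} For $\SL_n$ with $n\ge3$, is every invariant a function of the $n$ complexified Lyapunov exponents?

\end{document}
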